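\documentclass[letterpaper,12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{booktabs}
\usepackage{hyperref}

\let\le\leqslant
\let\ge\geqslant
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{FirstFit Coloring of Intervals is $5$-Competitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the competitive ratio of FirstFit on interval graphs.
The problem goes back to Woodall, and the ratio was known to lie between $5$ and $8$.
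We prove that FirstFit uses at most $5\omega-5$ colors on every interval graph with
clique number $\omega\ge2$. Together with the lower bound of Kierstead, Smith and
Trotter, this shows that the ratio is exactly $5$.
The same bound holds for circular-arc graphs, and $5p$ colors suffice on graphs of
pathwidth $p\ge1$. The proof rests on a potential function whose weights are read off
from the recursive composition of strategies, a method developed for lower bounds.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{online coloring} algorithm receives the vertices of a graph one at a time.
It has to fix the color of each vertex on arrival, so that adjacent vertices get
different colors. The simplest such algorithm is \emph{FirstFit}, which always picks the
least positive integer that does not appear on an earlier neighbor.

An online algorithm is judged by its \emph{competitive ratio}, which compares the number
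of colors it uses with the chromatic number. FirstFit has no constant ratio even on trees,
so the interesting questions concern special classes of graphs.

The most studied class is that of \emph{interval graphs}, the intersection graphs of
intervals on a line. Their chromatic number equals their clique number $\omega$.
Here FirstFit is a natural rule for allocating a resource: each request for a period of
time goes to the first unit that is free throughout that period.
The best possible online algorithm is known, and has ratio $3$~\cite{KT81}.
The ratio of FirstFit has remained open since Woodall~\cite{Woodall74} raised the problem
in the 1970s. The best bounds so far were $5$ from below~\cite{KST16} and $8$ from
above~\cite{NB08}; see~\cite{Short18,Curbelo24} for recent accounts.

\begin{definition}
Let $\FF(\omega)$ be the largest number of colors used by FirstFit, over all interval
graphs with clique number at most $\omega$ and all orders of their vertices.
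The \emph{absolute} competitive ratio of FirstFit on interval graphs is
$\sup_\omega \FF(\omega)/\omega$, and the \emph{asymptotic} one is
$\limsup_{\omega\to\infty}\FF(\omega)/\omega$.
\end{definition}

We answer the following two questions.

\begin{question}\label{que:ratio}
What is the competitive ratio of FirstFit on interval graphs?
\end{question}

\begin{question}\label{que:beyond}
Does FirstFit get worse when the line is replaced by a circle, or when some intersecting
intervals are allowed to share a color?
\end{question}

\subsection{Our Results}

\subsubsection*{Interval Graphs.}
Our main result is the following upper bound.

\begin{restatable}{theorem}{MainThm}\label{thm:main}
FirstFit uses at most $5\omega-5$ colors on every interval graph with clique number
$\omega\ge2$.
\end{restatable}

The matching lower bound is known.

\begin{theorem}[Kierstead, Smith and Trotter~\cite{KST16}]\label{thm:kst}
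For every $\varepsilon>0$ there is an interval graph $G$, and an order of its vertices,
on which FirstFit uses at least $(5-\varepsilon)\,\omega(G)$ colors.
\end{theorem}

The two theorems settle Question~\ref{que:ratio}.

\begin{restatable}{corollary}{RatioCor}\label{cor:ratio}
The absolute and the asymptotic competitive ratio of FirstFit on interval graphs are both
equal to $5$.
\end{restatable}

Our potential can be explained by a recursive composition of strategies, similar to that of
Chybowska-Sok\'o\l{}, Gutowski, Junosza-Szaniawski, Mikos and Polak~\cite{Short18}.
A strategy that forces some ratio is inserted, as a black box, in a small construction
that forces a better one, and the outcome is governed by a recurrence.
For FirstFit, recursions of this kind appear in~\cite{CS88,KST16}.
We use the method in the opposite direction. At ratio $5$ the recurrence preserves a linear
form, and we turn this form into a potential that no strategy can overcome.

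\subsubsection*{Other Classes.}
In terms of the ratio, the answer to Question~\ref{que:beyond} is negative.

\begin{restatable}{theorem}{ArcThm}\label{thm:arcs}
FirstFit uses at most $5\omega-5$ colors on every circular-arc graph with clique number
$\omega\ge2$.
\end{restatable}

\begin{restatable}{theorem}{PathThm}\label{thm:path}
FirstFit uses at most $5p$ colors on every graph of pathwidth $p\ge1$.
\end{restatable}

Interval graphs are circular-arc graphs and have pathwidth $\omega-1$.
Thus, by Theorem~\ref{thm:kst}, the factor $5$ is optimal in both statements.

\subsection{Related Work}

Kierstead~\cite{Kierstead88} gave the first linear upper bound, $40\omega$, and Kierstead
and Qin~\cite{KQ95} reduced it to $26\omega$. Pemmaraju, Raman and Varadarajan~\cite{PRV04}
introduced the \emph{column construction} and obtained $10\omega$. A closer analysis gives
$8\omega$, as shown by Narayanaswamy and Subhash Babu~\cite{NB08} and, in unpublished work,
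by Brightwell, Kierstead and Trotter.

The column construction is the earlier work closest to our proof. We take from it the idea
of scanning the colors upwards while maintaining a list of points that meets all intervals
of higher colors. We also take its basic observation, which is in essence our
Lemma~\ref{lem:support}. The potential is new, and so are the rules for moving and
splitting the points.

On the other side, Witsenhausen~\cite{Witsenhausen76} and Chrobak and
\'Slusarek~\cite{CS88} proved that the ratio is at least $4$.
\'Slusarek~\cite{Slusarek93} raised this to $4.45$, and Theorem~\ref{thm:kst} followed.

Dujmovi\'c, Joret and Wood~\cite{DJW12} reduced the case of pathwidth $p$ to interval
graphs, and obtained the bound $8(p+1)$. Theorem~\ref{thm:path} uses their reduction.

\section{Upper Bounds}

\subsection{Technical Overview}

This subsection explains where the potential comes from. It is informal, and the proofs do
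not depend on it.

\subsubsection*{Strategies against FirstFit.}
The opponent of the algorithm, called Presenter, may as well reveal the intervals in the
order of their colors. A strategy is then a stack of \emph{levels}, one for each color, in
which every interval meets every lower level. It is convenient to design the stack from the
top, so we measure the \emph{depth} of a level from there.

\subsubsection*{Recursive Composition of Strategies.}
Borrowing a term from~\cite{Short18}, let an \emph{$\alpha$-schema} be a family of
strategies that force $\alpha h-o(h)$ colors with clique number $h$.
Suppose that Presenter owns one, and wants to build $k$ levels with clique number
$k/\alpha$. In a place already covered by $a$ intervals there is room for a copy of the
schema with clique number $k/\alpha-a$. This copy supplies all levels of depth greater
than $\alpha a$.

Hence a clique of $a$ equal intervals that ends at depth $t$ lacks only $\alpha a-t$ levels.
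They must come from further cliques attached to its ends, and these lack levels in turn.
If the process ends with room to spare, it can be iterated to improve $\alpha$.
Such finite arrangements are called \emph{caps} in~\cite{KST16}.

Let $\alpha=5$. Consider a clique of size $a$, with free space on one side and an earlier
clique of size $b\le a$ on the other. Suppose that it ends at depth
\[
t=2a+b.
\]
It lacks $3a-b$ levels. Presenter can supply them with a clique of size $a+b$ on the free
side, followed by a clique of size $2(a-b)$ placed over the earlier clique.
The first ends at depth $2(a+b)+a$, so it satisfies the same relation.
So does the second, once we subtract $b$ from the numbers of covering intervals and $5b$
from the depth. Any other division of the $3a-b$ levels is worse for one of the two.
The process thus goes on forever, with sizes that follow the Fibonacci recurrence.

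\subsubsection*{From the Recurrence to a Potential.}
Suppose that the free side is already covered, with $y_j$ intervals in the place of the
$j$-th future clique. The critical depth then becomes
\[
2a+b+\Big(y_1+\frac{y_2}{2}+\frac{y_3}{4}+\cdots\Big).
\]
The weights add up to $5$, and both neighbors have weight $1$.
Our potential consists of this expression, its mirror image, and a symmetric expression for
the case in which Presenter works on both sides at once.

A general strategy need not consist of cliques and schemas. To handle all strategies we
evaluate the potential from the bottom up, on a list of points that we adjust after each
level. We show that the potential of every point on the list grows by $1$ per level.
It never exceeds $5\omega$, which gives the bound.

\subsection{Preliminaries}

\begin{definition}
A \emph{wall} of height $k$ is a sequence $L_1,\dots,L_k$ of nonempty finite families of
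closed bounded intervals, called \emph{levels}, such that
\begin{enumerate}
\item the intervals in each level are pairwise disjoint,
\item for $j<m$, every interval of $L_m$ meets some interval of $L_j$.
\end{enumerate}
For $0\le m\le k$, the \emph{load} $\lambda_m(p)$ of a point $p\in\Real$ is the number of
levels among $L_1,\dots,L_m$ that have an interval containing $p$.
\end{definition}

\begin{observation}\label{obs:wall}
The color classes of a FirstFit coloring of a family of intervals form a wall, and
$\max\lambda_k$ is the clique number.
\end{observation}

From now on we fix a wall of height $k$.

\begin{definition}
A \emph{list} is a nonempty finite sequence $x_1\le\dots\le x_n$ of points.
Its terms are called \emph{columns}, and consecutive terms are \emph{neighbors}.
Terms with different indices count as different columns even if they are equal as points.
An \emph{$m$-list} is a list such that every interval of $L_{m+1},\dots,L_k$ contains a column.
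\end{definition}

Suppose that $m<k$ and an $m$-list is given. A point is \emph{covered} if it lies in an
interval of $L_{m+1}$. A column is \emph{served} if it is covered or has a covered neighbor.
At least one column is covered, because $L_{m+1}$ is nonempty.

Let $x$ be an uncovered column with a covered neighbor $z$. The \emph{approach} of $x$
towards $z$ is the set of uncovered points in the closed segment between $x$ and $z$.
Every interval of $L_{m+1}$ contains a column, so the only one that meets this segment is
the one containing $z$. The approach is therefore a half-open interval that starts at $x$
and ends at that interval.

\begin{lemma}\label{lem:support}
Given an $m$-list, every interval of $L_{m+2},\dots,L_k$ contains a covered column, or
contains the whole approach of some uncovered column towards a covered neighbor.
In particular, it contains a served column.
\end{lemma}

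\begin{proof}
Such an interval $I$ contains a column $x$, and we may assume that $x$ is uncovered.
Moreover, $I$ meets some $K\in L_{m+1}$. By symmetry, let $K$ lie to the right of $x$.
Since $K$ contains a column, there is a first covered column $z$ after $x$.
Let $y$ be the left neighbor of $z$, and let $w$ be the left end of the interval of
$L_{m+1}$ that contains $z$. Then $y$ is uncovered and $x\le y<w$.
The interval $K$ does not start before $w$, so $I$ contains $[x,w]$.
In particular it contains $[y,w)$, which is the approach of $y$ towards $z$.
\end{proof}

\subsection{Warm-up}

A linear potential with geometric weights already improves the factor $8$ to
$3+2\sqrt2<5.83$. The next lemma is not needed later, but it shows the pattern of the main
proof in a simpler setting.

\begin{lemma}\label{lem:warmup}
If $\omega=\max\lambda_k$, then $k\le(3+2\sqrt2)\,\omega$.
\end{lemma}

\begin{proof}
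Let $q=\sqrt2-1$. Given a list $x_1,\dots,x_n$ and a load function $\lambda$, put
$c_i=\lambda(x_i)$ for $1\le i\le n$, and $c_i=\omega$ for all other $i\in\Z$.
The \emph{weight} of $x_i$ is $W_i=\sum_{j\in\Z}q^{|i-j|}c_j$.
For every $m\le k$ we construct an $m$-list in which all weights, with respect to
$\lambda_m$, are at least $qm$. Any $0$-list will do for $m=0$.

Passing from $\lambda_m$ to $\lambda_{m+1}$ adds at least $q$ to the weight of every served
column. Now, as long as some weight is below $q(m+1)$, delete a column of minimum weight.
We claim that such a deletion does not decrease any remaining weight.
Then all served columns survive, and by Lemma~\ref{lem:support} we get an $(m+1)$-list.

Let $x_i$ be the deleted column, and let
\[
U=\sum_{j\ge1}q^{j-1}c_{i-j},\qquad V=\sum_{j\ge1}q^{j-1}c_{i+j}.
\]
If $i>1$, the inequality $W_{i-1}\ge W_i$ reads $U+q(c_i+qV)\ge c_i+qU+qV$, that is,
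$U\ge c_i+qV$. This also holds for $i=1$, as then $U=\omega/(1-q)\ge V$.
Symmetrically, $V\ge c_i+qU$. Combining the two gives $(1-q)U\ge c_i$ and $(1-q)V\ge c_i$.
The deletion changes the weight of $x_{i+d}$ by $q^d((1-q)U-c_i)$, and the weight of
$x_{i-d}$ by $q^d((1-q)V-c_i)$. This proves the claim.

For $m=k$ we obtain $qk\le\frac{1+q}{1-q}\,\omega$, and $\frac{1+q}{q(1-q)}=3+2\sqrt2$.
\end{proof}

\subsection{The Potential}

In this subsection $\lambda\colon\Real\to\{0,1,2,\dots\}$ is any function with finitely many
values, and $x_1,\dots,x_n$ is any list. Put $x_0=-\infty$ and $x_{n+1}=+\infty$.

\begin{definition}\label{def:potential}
Each column $x_i$ has five \emph{parameters}. The first three are
\[
c(x_i)=\lambda(x_i),\qquad
\ell(x_i)=\max_{x_{i-1}\le p\le x_i}\lambda(p),\qquad
r(x_i)=\max_{x_i\le p\le x_{i+1}}\lambda(p),
\]
where $p$ ranges over real numbers. The other two are given by $A(x_1)=2\ell(x_1)$,
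$B(x_n)=2r(x_n)$, and
\begin{align*}
A(x_i)&=\max\big\{2\ell(x_i),\ c(x_{i-1})+\tfrac12A(x_{i-1})\big\}&&\text{for }i>1,\\
B(x_i)&=\max\big\{2r(x_i),\ c(x_{i+1})+\tfrac12B(x_{i+1})\big\}&&\text{for }i<n.
\end{align*}
The \emph{potential} of a column is $\Phi=\max\{P,Q,T\}$, where
\[
P=2c+A+r,\qquad Q=2c+B+\ell,\qquad T=\frac{7c+2A+2B}{3}.
\]
\end{definition}

We omit the argument when the column is clear. Reflecting the line exchanges $\ell$ with
$r$, $A$ with $B$, and $P$ with $Q$, and it preserves $\Phi$. Hence every statement below
has a mirror image. Increasing $\lambda$ pointwise does not decrease any parameter.
Every column satisfies
\[
c\le\ell\le A/2\qquad\text{and}\qquad c\le r\le B/2.
\]
By induction along the list, $A,B\le2\max\lambda$. Therefore
\begin{equation}\label{eq:five}
\Phi\le5\max\lambda.
\end{equation}

We need two lemmas about the potential. The first compares its three terms.

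\begin{lemma}\label{lem:compare}
Let $x$ be a column, with parameters $c,\ell,r,A,B$.
\begin{enumerate}
\item[(a)] If $B=2c$, then $\Phi(x)=P(x)$.
\item[(b)] If $A=2\ell$, then $T(x)\le\frac13\big(P(x)+2Q(x)\big)$.
\item[(c)] If $r=c$ and $x$ has a right neighbor $z$, then $\Phi(z)\le\max\{P(x),\,c+2B\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $r=c$, so $P=3c+A$. From $A\ge\ell+c$ we get $Q=4c+\ell\le P$.
From $A\ge2c$ we get $T=(11c+2A)/3\le P$.

(b) We have $P+2Q=6c+r+4\ell+2B\ge7c+2A+2B=3T$.

(c) Put $E=c+2B$, and note that $P(x)=3c+A$. The assumption gives $c(z)\le\ell(z)=c$, and
so $A(z)=\max\{2c,c+A/2\}=c+A/2$. Moreover, $c(z)+B(z)/2\le B$ and $r(z)\le B(z)/2$.
It follows that
\begin{align*}
Q(z)&=2\big(c(z)+\tfrac12B(z)\big)+c\le E,\\
P(z)&\le c(z)+\big(c(z)+\tfrac12B(z)\big)+A(z)\le2c+B+\tfrac12A=\tfrac12\big(P(x)+E\big),\\
3T(z)&=3c(z)+4\big(c(z)+\tfrac12B(z)\big)+2A(z)\le5c+4B+A=P(x)+2E.\qedhere
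\end{align*}
\end{proof}

The second lemma gives three ways to change a list without lowering the potential.

\begin{lemma}\label{lem:operations}
Let $x_j$ be a column. Apply one of the following operations, keeping $\lambda$ fixed.
\begin{enumerate}
\item \emph{Deletion.} Remove $x_j$, provided that $n\ge2$.
\item \emph{Move.} Replace $x_j$ by a point $u\in[x_{j-1},x_{j+1}]$ such that $\lambda(u)$ is
the maximum of $\lambda$ on the closed segment between $x_j$ and $u$.
\item \emph{Split.} Replace $x_j$ by two columns $u\in[x_{j-1},x_j]$ and $v\in[x_j,x_{j+1}]$
such that $\lambda(u)$ is the maximum of $\lambda$ on $[u,x_j]$, $\lambda(v)$ is the maximum
of $\lambda$ on $[x_j,v]$, and
\[
\max\{A(x_j),B(x_j)\}\le2\max\{\lambda(u),\lambda(v)\}.
\]
\end{enumerate}
Then the potential of every other column does not decrease, and the potential of each
column that replaces $x_j$ is at least the old potential of $x_j$.
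\end{lemma}

\begin{proof}
We prove the same statement for each of the five parameters.

After a deletion, no value of $c$ changes and no value of $\ell$ or $r$ decreases.
Columns to the right of $x_j$ keep their value of $B$. If $j>1$, then the new value of
$B(x_{j-1})$, in terms of the old parameters, is $\max\{2r(x_{j-1}),B(x_j)\}$.
This is at least its old value, because $c(x_j)\le B(x_j)/2$.
The recurrence for $B$ is monotone, so $B$ does not decrease further to the left either.
The argument for $A$ is symmetric.

For a move, assume by symmetry that $u\ge x_j$. Then $\lambda(u)\ge\lambda(x_j)$.
The maximum of $\lambda$ on $[u,x_{j+1}]$ equals its maximum on $[x_j,x_{j+1}]$, and the
segment $[x_{j-1},u]$ contains $[x_{j-1},x_j]$. So no value of $c$, $\ell$ or $r$ decreases,
and hence no value of $A$ or $B$ does.

For a split, let $M=\max\{\lambda(u),\lambda(v)\}$. The maximum of $\lambda$ is $\ell(x_j)$
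on $[x_{j-1},u]$, it is $M$ on $[u,v]$, and it is $r(x_j)$ on $[v,x_{j+1}]$.
Thus $c(u)\ge c(x_j)$, $\ell(u)=\ell(x_j)$ and $A(u)=A(x_j)$. Moreover,
\[
r(u)=M\ge B(x_j)/2\ge r(x_j)\qquad\text{and}\qquad B(u)\ge2M\ge B(x_j).
\]
Columns to the left of $u$ keep $c$, $\ell$, $r$ and $A$. Their values of $B$ do not
decrease, since $c(u)\ge c(x_j)$ and $B(u)\ge B(x_j)$.
The argument for $v$, and for the columns to its right, is symmetric.
\end{proof}

\subsection{The \texorpdfstring{$5\omega$}{5ω} Upper Bound}

We process a level in two steps. First we adjust the list, with the loads unchanged.
Then we add the level to the loads.

Throughout, $m<k$ is fixed, and the word \emph{covered} refers to $L_{m+1}$.
An uncovered column is \emph{single} if it has exactly one covered neighbor, and
\emph{double} if it has two. For such a column $x$, let $M(x)$ be the maximum of $\lambda_m$
over its approach, or over the union of its two approaches.

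\begin{definition}
An $m$-list is \emph{prepared} if, with parameters taken with respect to $\lambda_m$,
\begin{enumerate}
\item every column is covered, single or double,
\item every single column $x$ has $c(x)=M(x)$,
\item every double column $x$ has $\max\{A(x),B(x)\}>2M(x)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:prepare}
If there is an $m$-list in which all potentials with respect to $\lambda_m$ are at least $s$,
then there is a prepared $m$-list with the same property.
\end{lemma}

\begin{proof}
We change the list in three phases.
\begin{enumerate}
\item Delete all columns that are not served.
\item Move every single column to a point of maximum load in its approach.
\item While some double column $x$ has $\max\{A(x),B(x)\}\le2M(x)$, split it into a point of
maximum load in its left approach and a point of maximum load in its right approach.
\end{enumerate}
An approach is an interval that starts at its column. Hence all these operations are allowed
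by Lemma~\ref{lem:operations}, and all potentials remain at least $s$.

A split replaces a double column by two single ones, possibly equal as points, so the third
phase ends. Covered columns are never touched. Every moved or newly created column has
maximum load in its new approach, which is a part of the old one.
So the three conditions of the definition hold.

It remains to check that we have an $m$-list. The intervals of $L_{m+1}$ keep their columns.
Apply Lemma~\ref{lem:support} to the original list and an interval $I$ of a higher level.
If $I$ contains a covered column, it still does. Otherwise $I$ contains the whole approach of
a column $y$ towards a covered neighbor. The column $y$ is not deleted. It stays in place, or
moves within this approach, or is split so that one of the new columns lies in this approach.
In each case $I$ contains a column.
\end{proof}

\begin{lemma}\label{lem:gain}
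Suppose that all potentials of a prepared $m$-list with respect to $\lambda_m$ are at least
$s$. Then all its potentials with respect to $\lambda_{m+1}$ are at least $s+1$, and those of
the covered columns are at least $s+2$.
\end{lemma}

\begin{proof}
Unprimed symbols refer to $\lambda_m$, and primed symbols refer to $\lambda_{m+1}$.
No parameter decreases. A covered column has $c'=c+1$, so each of $P$, $Q$, $T$ grows by at
least $2$. This proves the last assertion.

Let $x$ be an uncovered column with a covered right neighbor $z$, and let $b$ be the maximum
of $\lambda_m$ on the approach of $x$ towards $z$. Then $x$ satisfies
\begin{equation}\label{eq:fed}
r>b\ \Longrightarrow\ r'\ge r+1,\qquad\qquad B>2b\ \Longrightarrow\ B'\ge B+1.
\end{equation}
Indeed, if $r>b$, then the maximum that defines $r$ is attained at a covered point.
If $B>2b$, then either $B=2r$ with $r>b$, or $B=c(z)+B(z)/2$, and in the latter case we use
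$c'(z)=c(z)+1$. The mirror image of~\eqref{eq:fed} applies to a column with a covered left
neighbor.

\subsubsection*{Double columns.}
Let $x$ be double, and let $a$ and $b$ be the maxima of $\lambda_m$ on its left and right
approach. By symmetry we may assume that $B>2\max\{a,b\}$. Then $B'\ge B+1$
by~\eqref{eq:fed}.

If $A>2a$, then also $A'\ge A+1$, and each of $P$, $Q$, $T$ grows by at least $1$.
Otherwise $A=2\ell=2a$, because $A\ge2\ell\ge2a$. Since $a\le B/2$ and $r\le B/2$, we get
\[
P=2c+2a+r\le2c+a+B=Q.
\]
Lemma~\ref{lem:compare}(b) gives $T\le Q$. Thus $Q=\Phi\ge s$, and $Q'\ge s+1$.

\subsubsection*{Single columns.}
Let $x$ be single. By symmetry we may assume that its covered neighbor $z$ is on the right.
The list is prepared, so~\eqref{eq:fed} holds with $b=c$. We claim that $x$ also satisfies
\begin{equation}\label{eq:wait}
A>2\ell\ \Longrightarrow\ A'\ge A+\tfrac12.
\end{equation}
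If $A>2\ell$, then $x$ has a left neighbor $y$, and $A=c(y)+A(y)/2$.
As $\ell\ge c(y)$, this gives $A(y)>2c(y)$. Both $x$ and $y$ are uncovered, so $y$ is single
and its covered neighbor is on the left. Moreover $c(y)=M(y)$. The mirror image
of~\eqref{eq:fed} yields $A'(y)\ge A(y)+1$, which proves~\eqref{eq:wait}.

We distinguish two cases.

\subsubsection*{Case 1: $P<s$.}
Then $\Phi\ne P$, so $B>2c$ by Lemma~\ref{lem:compare}(a), and $B'\ge B+1$
by~\eqref{eq:fed}. If $Q\ge s$, then $Q'\ge s+1$.
Otherwise $T\ge s>\max\{P,Q\}$, so $A>2\ell$ by Lemma~\ref{lem:compare}(b).
Now~\eqref{eq:wait} gives
\[
T'\ge T+\tfrac13\big(2\cdot\tfrac12+2\cdot1\big)\ge s+1.
\]

\subsubsection*{Case 2: $P\ge s$.}
If $P'\ge s+1$ we are done, so assume that $P'<s+1$. Loads are integers, hence $r'=r$.
By~\eqref{eq:fed} this forces $r'=r=c=c'$. In particular $P=3c+A$ and $P'=3c+A'$.

Put $E=c+2B'$. The column $z$ is covered, so Lemma~\ref{lem:compare}(c), applied to
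$\lambda_{m+1}$, gives
\[
s+2\le\Phi'(z)\le\max\{P',E\}.
\]
Therefore $E\ge s+2$. If $A>2\ell$, then $P'\ge s+\frac12$ by~\eqref{eq:wait}, and
\[
T'=\frac{2P'+E}{3}\ge\frac{(2s+1)+(s+2)}{3}=s+1.
\]
If $A=2\ell$, then
\[
Q'\ge2c+B'+\frac A2=\frac{P+E}{2}\ge s+1.
\]
In all cases $\Phi'(x)\ge s+1$.
\end{proof}

\begin{corollary}\label{cor:wall}
Every wall of height $k\ge2$ satisfies $k\le5\max\lambda_k-5$.
\end{corollary}

\begin{proof}
In every interval of $L_2,\dots,L_k$ choose a point that also lies in an interval of $L_1$.
These points form a $1$-list. With respect to $\lambda_1$, each column has $c=\ell=r=1$ and
$A=B=2$, so its potential is $5$.

Every $m$-list is also an $(m+1)$-list. Hence Lemmas~\ref{lem:prepare} and~\ref{lem:gain}
give, for each $m=1,\dots,k-1$, a prepared $m$-list in which all potentials with respect to
$\lambda_m$ are at least $m+4$. The list for $m=k-1$ has a covered column.
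By Lemma~\ref{lem:gain}, its potential with respect to $\lambda_k$ is at least $k+5$.
Now apply~\eqref{eq:five}.
\end{proof}

\MainThm*

\begin{proof}
As $\omega\ge2$, FirstFit uses $k\ge2$ colors. The bound follows from
Observation~\ref{obs:wall} and Corollary~\ref{cor:wall}.
\end{proof}

\RatioCor*

\begin{proof}
Since $\FF(1)=1$, Theorem~\ref{thm:main} shows that both ratios are at most $5$.
For the converse, take a graph from Theorem~\ref{thm:kst} together with its FirstFit coloring.
Replace every interval by $t$ equal copies, and present the copies in the order of the
original colors. By induction on $m$, the copies of an interval of color $m$ receive the
colors $(m-1)t+1,\dots,mt$. Thus the clique number and the number of colors are both
multiplied by $t$, and the asymptotic ratio is at least $5-\varepsilon$ for every
$\varepsilon>0$.
\end{proof}

\section{Beyond Interval Graphs}

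\ArcThm*

\begin{proof}
Represent the graph by closed arcs of $\Real/\Z$, none of which is the whole circle.
Suppose that FirstFit uses $k$ colors. Each arc lifts to a periodic family of disjoint
intervals in $\Real$, and we give these intervals the color of the arc.
Lifted intervals of the same color are disjoint, and each lifted interval meets a lifted
interval of every smaller color. No point lies in more than $\omega$ of them.

Choose one lifted interval of color $k$. Recursively, for every chosen interval and every
smaller color, choose one lifted interval of that color that meets it.
The chosen intervals form a wall of height $k$ with loads at most $\omega$, and
Corollary~\ref{cor:wall} applies.
\end{proof}

\PathThm*

\begin{proof}
We follow the reduction of~\cite{DJW12}. Pathwidth $p$ means that we can assign closed
intervals to the vertices so that adjacent vertices get intersecting intervals, and no point
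lies in more than $p+1$ intervals. Suppose that FirstFit uses $k$ colors, where $k\ge2$
because the graph has an edge.

Let $L_m$ consist of the connected components of the union of the intervals of color $m$.
Every vertex of color $m$ has a neighbor of each smaller color, so $L_1,\dots,L_k$ is a wall.
Its loads are at most $p+1$, and Corollary~\ref{cor:wall} gives $k\le5(p+1)-5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS88}
M.~Chrobak and M.~\'Slusarek.
On some packing problem related to dynamic storage allocation.
\emph{RAIRO Informatique Th\'eorique et Applications}, 22:487--499, 1988.

\bibitem{Short18}
J.~Chybowska-Sok\'o\l{}, G.~Gutowski, K.~Junosza-Szaniawski, P.~Mikos, and A.~Polak.
Online coloring of short intervals. arXiv:1802.09503, 2018.

\bibitem{Curbelo24}
I.~R. Curbelo.
Online coloring of short interval graphs and two-count interval graphs.
arXiv:2412.17193, 2024.

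\bibitem{DJW12}
V.~Dujmovi\'c, G.~Joret, and D.~R. Wood.
An improved bound for First-Fit on posets without two long incomparable chains.
\emph{SIAM Journal on Discrete Mathematics}, 26:1068--1075, 2012.

\bibitem{Kierstead88}
H.~A. Kierstead.
The linearity of First-Fit coloring of interval graphs.
\emph{SIAM Journal on Discrete Mathematics}, 1:526--530, 1988.

\bibitem{KQ95}
H.~A. Kierstead and J.~Qin.
Coloring interval graphs with First-Fit.
\emph{Discrete Mathematics}, 144:47--57, 1995.

\bibitem{KST16}
H.~A. Kierstead, D.~A. Smith, and W.~T. Trotter.
First-fit coloring on interval graphs has performance ratio at least 5.
\emph{European Journal of Combinatorics}, 51:236--254, 2016.

\bibitem{KT81}
H.~A. Kierstead and W.~T. Trotter.
An extremal problem in recursive combinatorics.
\emph{Congressus Numerantium}, 33:143--153, 1981.

\bibitem{NB08}
N.~S. Narayanaswamy and R.~Subhash Babu.
A note on First-Fit coloring of interval graphs.
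\emph{Order}, 25:49--53, 2008.

\bibitem{PRV04}
S.~V. Pemmaraju, R.~Raman, and K.~Varadarajan.
Buffer minimization using max-coloring.
In \emph{Proceedings of SODA 2004}, pages 562--571.

\bibitem{Slusarek93}
M.~\'Slusarek.
A lower bound for the First-Fit coloring of interval graphs.
\emph{Zeszyty Naukowe Uniwersytetu Jagiello\'nskiego, Prace Informatyczne}, 5:25--32, 1993.

\bibitem{Witsenhausen76}
H.~S. Witsenhausen.
On Woodall's interval problem.
\emph{Journal of Combinatorial Theory, Series A}, 21:222--229, 1976.

\bibitem{Woodall74}
D.~R. Woodall.
Problem no.~4.
In \emph{Combinatorics (Proceedings of the British Combinatorial Conference 1973)},
London Mathematical Society Lecture Note Series 13. Cambridge University Press, 1974.

\end{thebibliography}

\appendix

\section{Open Problems}

Table~\ref{tab:bounds} collects the successive bounds on the competitive ratio of FirstFit
on interval graphs.

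\begin{table}[h]
\centering
\caption{Bounds on the competitive ratio of FirstFit}
\label{tab:bounds}
\begin{tabular}{@{}lll@{}}
\toprule
ratio & bound & source\\
\midrule
$4$    & lower & Witsenhausen~\cite{Witsenhausen76}; Chrobak and \'Slusarek~\cite{CS88}\\
$4.45$ & lower & \'Slusarek~\cite{Slusarek93}\\
$5$    & lower & Kierstead, Smith and Trotter~\cite{KST16}\\
\addlinespace
$40$   & upper & Kierstead~\cite{Kierstead88}\\
$26$   & upper & Kierstead and Qin~\cite{KQ95}\\
$10$   & upper & Pemmaraju, Raman and Varadarajan~\cite{PRV04}\\
$8$    & upper & Narayanaswamy and Subhash Babu~\cite{NB08}\\
$5$    & upper & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{table}

The ratio is now known, but we have not determined the lower-order term of $\FF(\omega)$.

\begin{question}
Is $5\omega-\FF(\omega)$ unbounded, and if so, how fast does it grow?
\end{question}

On unit intervals the ratio of FirstFit is $2$~\cite{CS88}. It would also be interesting to
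know how it passes from $2$ to $5$ when the lengths are restricted to $[1,\sigma]$, as
in~\cite{Short18}, and $\sigma$ grows.

\end{document}
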